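\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\avv}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title{Periodic and statistically stationary solutions of the forced 1d isentropic Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

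\begin{document}
\maketitle

\begin{abstract}
We consider an inviscid isentropic gas in a closed tube, with any adiabatic exponent $\gamma>1$, no damping, and a forcing of arbitrary size. We show that at every positive time the bounded entropy solutions obey an $L^\infty$ estimate which depends on the initial state only through its mass. Two existence results follow. First, every periodic body force and every periodic motion of a piston admit an entropy solution with the same period. Second, a force which is white in time admits a statistically stationary entropy solution.
\end{abstract}
\tableofcontents

\section{Introduction}

A column of gas enclosed in a tube and shaken by a piston or a body force is a basic configuration of nonlinear acoustics. At resonance, the linear theory predicts unbounded growth. The asymptotic theories of Betchov \cite{Bet} and Chester \cite{Che} predict instead that shocks appear and that the flow settles into a periodic regime. Since the model has no viscosity and no friction, and since the walls reflect all the waves, the shocks alone have to remove the energy supplied. The mathematical problem is to prove that they do so, and that a periodic or statistically stationary regime exists.

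For periodic forcing, existence is known for viscous gases (Matsumura--Nishida \cite{MN}, Feireisl et al.\ \cite{FMPS}) and for scalar conservation laws (Takeno \cite{Tak}). For hyperbolic systems it is known when the waves can leave the domain, either through a dissipative boundary \cite{Qu} or because the flow is supersonic \cite{Ts20}. The closest result to ours is due to Tsuge \cite{Ts23}, who constructed periodic entropy solutions of the isentropic Euler equations between fixed walls for a \emph{small} force. To our knowledge, the problem has remained open for large forces and for an oscillating piston.

For random forcing, invariant measures were obtained for the Burgers equation by E--Khanin--Mazel--Sinai \cite{EKMS} and for more general scalar laws by Debussche--Vovelle \cite{DV}. Berthelin--Vovelle \cite{BV} constructed martingale entropy solutions of the isentropic Euler equations and raised the question of invariant measures. Stationary solutions have since been found in the presence of viscosity \cite{BFHM} or of a linear damping \cite{KTT}. We know of no such result without one of these mechanisms.

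Both questions call for a decay estimate that is effective at large amplitude. The estimate of Glimm--Lax \cite{GL} concerns small oscillations. The decay theorems of Chen--Frid \cite{CF} and Talamini \cite{Tal} concern unforced solutions and integral norms. Invariant regions depending on $x$, as in \cite{HLY}, give time-independent bounds for particular source terms, but these bounds depend on the size of the data.

The system studied here is
\begin{gather}
\rho_t+(\rho u)_x=0,\qquad (\rho u)_t+(\rho u^2+p(\rho))_x=\rho f,\qquad 0<x<X(t),\label{eq:euler}\\
u(t,0)=0,\qquad u(t,X(t))=\dot X(t),\label{eq:walls}
\end{gather}
where $\rho\ge0$ is the density, $u$ the velocity, $f(t,x)$ the force and $X(t)>0$ the position of the piston. The pressure is
\begin{equation}
p(\rho)=\frac{\theta^2}{\gamma}\rho^\gamma,\qquad \gamma>1,\qquad \theta=\frac{\gamma-1}{2}.
\end{equation}
The constant in front of $\rho^\gamma$ is only a choice of units. Vacuum is allowed, and we set $u=0$ where $\rho=0$.

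\medskip
\noindent\textbf{A bound independent of the initial state.}
Theorem~\ref{thm:bound} bounds $|u|+\rho^\theta$ by $C(1+1/t)$, where $C$ depends only on $\gamma$, the mass and the forcing. The starting point is the method by which Bastin, Coron and Hayat \cite{BCH} prove $L^\infty$ stability for scalar laws coupled through a boundary feedback. They integrate a high power $u^n$ against the weight $e^{-n\nu x}$, use the entropy inequality, and let $n\to\infty$. (See \cite{CB} for classical solutions and \cite{Lax} for entropies with a large parameter.) In their setting, the variation of the weight across the domain is paid for by a boundary gain smaller than one.

A rigid wall has gain exactly one. After reflection the domain is a circle, on which no strictly monotone weight exists. We therefore replace $x$ by a periodic function built from the mass and energy densities of the solution. This function increases along every characteristic that carries a nearly maximal Riemann invariant, provided that the energy per unit mass is small compared with the square of that maximum. The idea of correcting the Riemann invariants by primitives of the mass and the energy is already present in \cite{Ts23}. The smallness of the energy is proved separately. For this we use the interaction identity of \cite{GP}, and we average over long times in the spirit of \cite{CF}, but in a limit where the mass tends to zero.

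\medskip
\noindent\textbf{Time-periodic solutions.}
Theorem~\ref{thm:per} provides a periodic entropy solution for every mass, every period, every bounded force and every piston motion with bounded acceleration. There is no smallness or non-resonance condition.

\medskip
\noindent\textbf{Statistically stationary solutions.}
Theorem~\ref{thm:stat} provides a stationary martingale entropy solution in a closed tube, without damping. Its $L^\infty$ norm has Gaussian tails. Remark~\ref{rem:torus} shows that the corresponding statement without walls is false in general.

\medskip
\noindent\textbf{Organization of the paper.}
The results are stated in Section~\ref{sec:main}. Section~\ref{sec:entropy} contains the definition of entropy solutions and the classical tools that we use. The energy is estimated in Section~\ref{sec:energy}. The weighted Lyapunov argument, which completes the proof of Theorem~\ref{thm:bound}, is in Section~\ref{sec:sup}. Theorems~\ref{thm:per} and~\ref{thm:stat} are proved in Sections~\ref{sec:per} and~\ref{sec:stat}. The more standard arguments are in the appendices.

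\section{Main results}\label{sec:main}

Let $\T=\R/\mathbb Z$, and write $\overline h=\int_\T h\,dx$. The body force, the piston and the noise will all be reduced to the system
\begin{equation}\label{eq:sys}
\begin{cases}
\rho_t+(\rho(u+Z))_x=0,\\
(\rho u)_t+(\rho u(u+Z)+p(\rho))_x=\rho(F+Gu),
\end{cases}\qquad x\in\T,
\end{equation}
where $Z$, $Z_x$, $F$ and $G$ are bounded measurable functions of $(t,x)$. Entropy solutions are understood in the sense of Definition~\ref{def:sol}. Their mass $m=\overline\rho$ is constant, and we always assume $m>0$. We set
\begin{equation}\label{eq:Lambda}
\Lambda=m^\theta+\|\overline{\rho u}/m\|_\infty+\|Z\|_\infty+\|Z_x\|_\infty+\|G\|_\infty+\|F\|_\infty^{1/2},
\end{equation}
the norms being taken over the time interval under consideration.

\begin{theorem}[Bound independent of the initial state]\label{thm:bound}
There is a constant $C_*\ge1$, depending only on $\gamma$, such that every entropy solution of \eqref{eq:sys} on $(0,T)\times\T$ satisfies
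\begin{equation}\label{eq:bound}
|u(t,x)|+\rho(t,x)^\theta\le C_*\Big(\Lambda+\frac1t\Big)\qquad\text{for a.e. }(t,x).
\end{equation}
\end{theorem}

We call a solution \emph{symmetric} if $\rho$ and $G$ are even in $x$, while $u$, $Z$ and $F$ are odd. This is the usual way to impose rigid walls at $x=0$ and $x=1/2$. A symmetric solution has $\overline{\rho u}=0$, so that $\Lambda$ involves only the mass and the coefficients.

To put \eqref{eq:euler}--\eqref{eq:walls} in this form, let $L=2X$ and
\begin{equation}\label{eq:change}
x=Ly,\qquad d\tau=L^{-1-\theta}dt,\qquad \rho=L^{-1}\tilde\rho,\qquad u=\dot Ly+L^{-\theta}\tilde u .
\end{equation}
In the variables $(\tau,y)$, with $0<y<1/2$, the pair $(\tilde\rho,\tilde u)$ solves \eqref{eq:sys} with
\begin{equation}\label{eq:coef}
Z=0,\qquad F=L^\gamma(f-\ddot Ly),\qquad G=(\theta-1)L^\theta\dot L .
\end{equation}
We extend $F$ to $\T$ as an odd function. An \emph{entropy solution of \eqref{eq:euler}--\eqref{eq:walls}} is the image by \eqref{eq:change} of a symmetric entropy solution of \eqref{eq:sys}, \eqref{eq:coef}. It conserves mass and satisfies the usual entropy inequalities inside the tube (Remark~\ref{rem:phi}).

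\begin{theorem}[Time-periodic solutions]\label{thm:per}
Let $\gamma>1$, $T>0$ and $M>0$. Assume that $X\in W^{2,\infty}(\R)$ is positive, that $f$ is bounded and measurable, and that both are $T$-periodic in time. Then \eqref{eq:euler}--\eqref{eq:walls} has a bounded $T$-periodic entropy solution of mass $M$.

Moreover, there is $C=C(\gamma,M,X,f)$ such that every entropy solution of mass $M$ defined for $t>0$ satisfies $|u|+\rho^\theta\le C(1+1/t)$ a.e.
\end{theorem}

For the last result the walls are fixed and the force is white in time:
\begin{equation}\label{eq:spde}
d\rho+(\rho u)_x\,dt=0,\qquad d(\rho u)+(\rho u^2+p(\rho))_x\,dt=\rho\,a(x)\cdot dW,\qquad x\in\T .
\end{equation}
Here $W$ is a standard two-sided Brownian motion in $\R^N$. The entropy pairs $(\eta_S,q_S)$ and the average $\av{\cdot}$ that appear below are defined in Section~\ref{sec:entropy}.

\begin{theorem}[Statistically stationary solutions]\label{thm:stat}
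Let $\gamma>1$ and $m>0$, and let $a\in C^\infty(\T;\R^N)$ be odd. There is a probability space carrying $W$ and a random field $U=(\rho,\rho u)$ on $\R\times\T$, with $\rho$ even, $u$ odd and $\overline\rho=m$, such that:
\begin{itemize}
\item[(i)] the law of $(U(h+\cdot),W(h+\cdot)-W(h))$ does not depend on $h\in\R$;
\item[(ii)] for every $t$, the increments of $W$ after $t$ are independent of the pair formed by $U|_{(-\infty,t)}$ and the increments of $W$ before $t$;
\item[(iii)] almost surely, for a.e.\ $t$, with $C=C(\gamma,m,a)$,
\begin{equation}\label{eq:gauss}
\big\||u(t)|+\rho(t)^\theta\big\|_{L^\infty(\T)}\le C\Big(1+\max_{t-1\le t'\le t}|W(t)-W(t')|\Big);
\end{equation}
\item[(iv)] $U$ is an entropy solution of \eqref{eq:spde}: for every smooth convex $S$, every smooth $\phi\ge0$ on $\T$ and a.e.\ $t_1<t_2$, almost surely,
\begin{multline}\label{eq:ito}
\Big[\int_\T\eta_S\phi\,dx\Big]_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int_\T\Big(q_S\phi_x+\tfrac12|a|^2\rho\av{S''(v)}\phi\Big)dx\,dt\\
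+\int_{t_1}^{t_2}\Big(\int_\T\rho\av{S'(v)}\phi\,a\,dx\Big)\cdot dW .
\end{multline}
\end{itemize}
\end{theorem}

\begin{remark}
The choices $S(v)=\pm1$ and $S(v)=\pm v$ in \eqref{eq:ito} give \eqref{eq:spde}. Now take $S(v)=v^2/2$ and $\phi=1$. By stationarity, the mean defect in \eqref{eq:ito} per unit time equals the injected power $\frac12\mathbb E\int\rho|a|^2dx$. Thus the solution dissipates energy at a positive rate as soon as $a\ne0$ a.e.
\end{remark}

\begin{remark}[Role of the walls]\label{rem:torus}
If $a=(\sin2\pi x,\cos2\pi x)$, then \eqref{eq:spde} has no stationary solution with mass $m>0$ and finite mean energy. Indeed, $\overline{\rho u}$ would be a martingale with constant finite second moment, which forces $\overline{\rho a_1}\equiv0$. The continuity equation then gives $\overline{\rho ua_2}\equiv0$. But the quadratic variation of $\overline{\rho ua_2}$ grows at a rate at least $(\overline{\rho a_2^2})^2>0$.
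\end{remark}

\section{Entropy solutions and compactness}\label{sec:entropy}

We use the notation
\[
\sigma=\rho^\theta,\qquad w=u+\sigma,\qquad z=u-\sigma,\qquad B=|u|+\sigma=\max(w,-z).
\]
Let $\lambda=(1-\theta)/(2\theta)>-1/2$, and let $\pi$ be the probability measure on $(-1,1)$ proportional to $(1-s^2)^\lambda ds$. Integration in $s$ against $\pi$ is denoted by $\av{\cdot}$, and \emph{inside the brackets $v$ stands for $u+\sigma s$}. An integration by parts gives
\begin{equation}\label{eq:ibp}
\av{(1-s^2)h'(s)}=2(\lambda+1)\av{s\,h(s)},\qquad h\in C^1([-1,1]).
\end{equation}
For $S\in C^2(\R)$ we set
\begin{equation}\label{eq:pairs}
\eta_S=\rho\av{S(v)},\qquad q_S=\rho\av{(u+\theta\sigma s)S(v)} .
\end{equation}
These are the weak entropy pairs of the isentropic Euler equations, and $\eta_S$ is a convex function of $U=(\rho,\rho u)$ when $S$ is convex \cite{LPT}. The functions $S=1$ and $S=v$ give $(\rho,\rho u)$ and $(\rho u,\rho u^2+p)$. The function $S=v^2/2$ gives the energy $E=\rho u^2/2+p/(\gamma-1)$ and its flux. We also set
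\[
Q_S=q_S+Z\eta_S,\qquad g_S=\rho\av{(F+Gu-\theta\sigma sZ_x)S'(v)} .
\]

\begin{definition}\label{def:sol}
Let $I$ be an open interval. A pair $(\rho,u)\in L^\infty_{\rm loc}(I\times\T)^2$ with $\rho\ge0$ is an \emph{entropy solution} of \eqref{eq:sys} if, for every convex $S\in C^2(\R)$,
\begin{equation}\label{eq:ent}
\partial_t\eta_S+\partial_xQ_S\le g_S\qquad\text{in }\mathcal D'(I\times\T).
\end{equation}
\end{definition}

The affine functions $S$ give \eqref{eq:sys} itself. The definition is invariant under the reflection $(x,u,Z,F)\mapsto(-x,-u,-Z,-F)$, which preserves $\Lambda$ and exchanges $w$ and $-z$. For $K>0$, it is also invariant under the scaling
\begin{equation}\label{eq:scaling}
(t,u,\sigma,Z,G,F)\mapsto(Kt,\,u/K,\,\sigma/K,\,Z/K,\,G/K,\,F/K^2),
\end{equation}
which divides $B$ and $\Lambda$ by $K$.

\begin{remark}\label{rem:phi}
Let $\varphi(t,x,\xi)$ be smooth, convex in $\xi$ and compactly supported in $t$. On a bounded range of $\xi$, it is an affine function of $\xi$ plus a superposition of the functions $(\xi-k)_+$ with the nonnegative weights $\varphi_{\xi\xi}(t,x,k)$. Since \eqref{eq:ent} extends to $S=(\cdot-k)_+$ by approximation, Definition~\ref{def:sol} is equivalent to
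\begin{equation}\label{eq:phi}
\iint\rho\big\langle\varphi_t+(u+Z+\theta\sigma s)\varphi_x+(F+Gu-\theta\sigma sZ_x)\varphi_\xi\big\rangle\,dx\,dt\ge0
\end{equation}
for all such $\varphi$, the derivatives being evaluated at $(t,x,v)$. By mollification, Lipschitz dependence on $(t,x)$ is enough. The chain rule shows that \eqref{eq:change}, together with $\xi=\dot Ly+L^{-\theta}\tilde\xi$, transforms \eqref{eq:phi} with the coefficients \eqref{eq:coef} into \eqref{eq:phi} with $Z=G=0$ and $F=f$.
\end{remark}

For the constructions we use the viscous system
\begin{equation}\label{eq:visc}
\begin{cases}
\rho_t+(\rho(u+Z))_x=\kappa\rho_{xx},\\
(\rho u)_t+(\rho u(u+Z)+p)_x=\chi(w)\chi(z)\rho(F+Gu)+\kappa(\rho u)_{xx},
\end{cases}
\end{equation}
where $\kappa>0$ and $\chi:\R\to[0,1]$ is smooth and even. The next two statements are adaptations of classical results. They are proved in Appendix~\ref{app:visc}.

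\begin{lemma}[Viscous solutions]\label{lem:visc}
Let $Z,F,G\in C([0,T];C^\infty(\T))$. For continuous initial data with positive density, \eqref{eq:visc} has a unique solution on $[0,T]$. It has positive density, is classical for $t>0$, and depends continuously on the data and the coefficients. It preserves mass and symmetry. Moreover:
\begin{itemize}
\item[(a)] $B$ is bounded in terms of $\max B(0)$, $T$ and the sup norms of $Z_x,F,G$, uniformly in $\kappa$;
\item[(b)] if $Z=0$, $\chi$ is supported in $(-K,K)$ and $B(0)\le K$, then $B\le K$;
\item[(c)] $\rho(T)\ge cm$, where $c\in(0,1]$ depends only on $\kappa$, $T$ and a bound for $|u+Z|$;
\item[(d)] the map $U(0)\mapsto U(T)$ is compact in $C(\T)^2$ on every set of data on which $B$ and $1/\rho$ are uniformly bounded.
\end{itemize}
\end{lemma}

\begin{proposition}[Compactness]\label{prop:comp}
Let $I$ be bounded and let $(\rho_k,u_k)$ be uniformly bounded on $I\times\T$. Assume that these are either entropy solutions of \eqref{eq:sys}, or classical solutions of \eqref{eq:visc} with $\kappa_k\to0$. In the second case the factor $\chi(w_k)\chi(z_k)$ is regarded as part of $F_k$ and $G_k$. Assume that $Z_k$ converges uniformly and that $\partial_xZ_k,F_k,G_k$ are uniformly bounded.

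Then a subsequence of $(\rho_k,\rho_ku_k)$ converges a.e.\ to some $(\rho,\rho u)$. If $\partial_xZ_k,F_k,G_k$ converge a.e.\ on $\{\rho>0\}$, the limit is an entropy solution for the limiting coefficients.
\end{proposition}

Finally, we shall use the periodic primitive
\[
(\cI h)(x)=\int_0^1(y-1)h(x+y)\,dy .
\]
It satisfies
\begin{equation}\label{eq:I}
(\cI h)_x=\cI(h_x)=h-\overline h,\qquad \|\cI h\|_{L^\infty(\T)}\le\|h\|_{L^1(\T)},\qquad h\le0\ \Rightarrow\ \cI h\ge0 .
\end{equation}

\section{Decay of the energy}\label{sec:energy}

By \eqref{eq:scaling}, a solution of very large amplitude is the same as a solution with $B\le1$ and $\Lambda$ very small. In particular its mass is small, so the energy has to be compared with the mass.

\begin{proposition}\label{prop:energy}
For every $\delta>0$ there are $T_\delta>0$ and $\varepsilon_\delta>0$, depending only on $\delta$ and $\gamma$, with the following property. If an entropy solution on $(t_0,t_1)\times\T$ satisfies $B\le1$ and $\Lambda\le\varepsilon_\delta$, then
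\[
\overline E(t)\le\delta m\qquad\text{for a.e. }t\in(t_0+T_\delta,t_1).
\]
\end{proposition}

\begin{proof}
Suppose that, for some $\delta$ and every integer $k\geq1$, the statement fails with $T_\delta=k^2$ and $\varepsilon_\delta=k^{-3}$. We omit the index $k$ on the corresponding solutions and pass to subsequences freely. The constants below do not depend on $k$. Note that $m\to0$, and that $|g_S|\le C_Sk^{-3}\rho$ for every polynomial $S$.

\medskip
\noindent\textbf{Step 1: a long interval with little dissipation.}
We have $\frac{d}{dt}\overline E\le Ck^{-3}m$. Hence, for large $k$, there is an interval of length $k^2$ on which $\overline E\ge\delta m/2$ a.e. Let
\[
D_S=g_S-\partial_t\eta_S-\partial_xQ_S,\qquad D=D_{v^2/2}\ge0 .
\]
Since $0\le\overline E\le m/2$, the measure $D$ has mass at most $Cm$ over this interval. We can therefore find an open subinterval $I$ of length $k$ with $D(I\times\T)\le Cm/k$.

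For a polynomial $S$ and a suitable $C_S$, the functions $C_Sv^2/2\pm S$ are convex on $[-1,1]$, which contains the range of $v$. Thus $|D_S|\le C_SD$, and
\begin{equation}\label{eq:small}
|\partial_t\eta_S+\partial_xQ_S|(I\times\T)\le C_S\,m/k .
\end{equation}
In particular the essential oscillation of $\overline{\eta_S}/m$ on $I$ is at most $C_S/k$. The map $S\mapsto(km)^{-1}\int_I\overline{\eta_S}\,dt$ defines a probability measure on $[-1,1]$. Let $\mu$ be a weak limit of these measures. Then
\begin{equation}\label{eq:mu}
\Big\|\frac{\overline{\eta_S}}m-\int S\,d\mu\Big\|_{L^\infty(I)}\to0,\qquad\int v\,d\mu=0,\qquad e:=\int v^2d\mu\ge\delta .
\end{equation}

\medskip
\noindent\textbf{Step 2: the interaction identity.}
Take two polynomials $S_1,S_2$, write $\eta_i,q_i,Q_i$ for the associated quantities, and put $r_i=\partial_t\eta_i+\partial_xQ_i$. If these functions are smooth, \eqref{eq:I} gives
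\[
\frac{d}{dt}\int_\T\eta_2\,\cI\eta_1\,dx=\overline{\eta_1Q_2-\eta_2Q_1}-\big(\overline{\eta_1}\,\overline{Q_2}-\overline{\eta_2}\,\overline{Q_1}\big)+\int_\T(r_2\,\cI\eta_1+\eta_2\,\cI r_1)\,dx .
\]
We apply this to space-time mollifications, integrate in time and remove the mollification. We have $\|\eta_i(t)\|_{L^1}\le Cm$, and $Z$ cancels in $\eta_1Q_2-\eta_2Q_1$. With \eqref{eq:I} and \eqref{eq:small} we obtain
\begin{equation}\label{eq:inter}
\int_I\int_\T(\eta_1q_2-\eta_2q_1)\,dx\,dt=\int_I\big(\overline{\eta_1}\,\overline{Q_2}-\overline{\eta_2}\,\overline{Q_1}\big)dt+O(m^2).
\end{equation}
For $S_1=1$ and $S_2=v$ the integrand on the left is $\rho p$. Hence
\begin{equation}\label{eq:high}
\int_I\int_\T\rho^{\gamma+1}\le Ckm^2,\qquad\frac1{km}\int_I\int_\T\rho\sigma\le Cm^{\theta/\gamma}\to0,
\end{equation}
where the second bound follows from the first by Jensen's inequality for the probability measure $\rho\,dx\,dt/(km)$. By \eqref{eq:pairs}, $|Q_S-\eta_{vS}|\le C_S\rho(\sigma+k^{-3})$. So \eqref{eq:mu} and \eqref{eq:high} show that the right-hand side of \eqref{eq:inter}, divided by $km^2$, converges to
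\begin{equation}\label{eq:right}
\iint(v'-v)S_1(v)S_2(v')\,d\mu(v)\,d\mu(v') .
\end{equation}
On the left-hand side we have
\begin{equation}\label{eq:left}
\eta_1q_2-\eta_2q_1=\theta\rho^2\avv{(v'-v)S_1(v)S_2(v')},
\end{equation}
where $v'=u+\sigma s'$ and $\avv{\cdot}$ denotes integration against $\pi(ds)\pi(ds')$.

Let $P(v,v')$ be a polynomial. Then $(v'-v)P$ is a finite sum of products $S_1(v)S_2(v')$, so we may substitute it for this product in \eqref{eq:right} and \eqref{eq:left}. Observe that $\rho^2(v'-v)^2=\rho^{\gamma+1}(s'-s)^2$. Let $\omega_k$ be the image of the measure
\[
\frac{\theta}{km^2}\,\rho^{\gamma+1}dx\,dt\quad\text{on }I\times\T
\]
under the map $(u,\sigma)$. By \eqref{eq:high}, we may assume that $\omega_k$ converges weakly to a finite measure $\omega$ on the compact set $\{\sigma\ge0,\ |u|+\sigma\le1\}$. We have proved that
\begin{equation}\label{eq:rel}
\int\avv{(s'-s)^2P(v,v')}\,d\omega(u,\sigma)=\iint(v'-v)^2P(v,v')\,d\mu(v)\,d\mu(v').
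\end{equation}
Both sides are integrals of $P$ against finite measures on $[-1,1]^2$. These measures are therefore equal, and \eqref{eq:rel} holds for every nonnegative Borel function $P$.

\medskip
\noindent\textbf{Step 3: $\omega$ is a nonzero point mass.}
Taking for $P$ the indicator of the diagonal gives $\omega(\{\sigma=0\})=0$. Next take for $P$ the indicator of $\{v=v_0\}$. The left-hand side vanishes because $\pi$ has no atom. The right-hand side equals $(v_0^2+e)\mu(\{v_0\})$. Thus $\mu$ has no atom, and $\mu\otimes\mu$ does not charge the diagonal. Neither does $\pi\otimes\pi$. We may consequently divide $P$ by $(v'-v)^2$ off the diagonal, and we find
\[
\int\avv{P(v,v')}\,\sigma^{-2}d\omega=\iint P\,d\mu\,d\mu .
\]
With $P=1$ we see that $\sigma^{-2}\omega$ is a probability measure, so the identity extends to bounded $P$ of either sign. The choices $P=vv'$ and $P=(v^2-e)(v'^2-e)$ give
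\[
\int u^2\,\sigma^{-2}d\omega=0,\qquad\int\big(u^2+\av{s^2}\sigma^2-e\big)^2\sigma^{-2}d\omega=0 .
\]
Hence $\omega$ is a nonzero multiple of the Dirac mass at $(0,\sigma_*)$, where $\sigma_*^2=e/\av{s^2}>0$.

\medskip
\noindent\textbf{Step 4: contradiction.}
Step 3 describes a gas whose dense parts are at rest, at a fixed positive pressure, and surrounded by vacuum. This is not compatible with the momentum equation. To see it, let $c_*=\theta^2\sigma_*^2/\gamma$, so that $|p-c_*\rho|\le C\rho|\sigma-\sigma_*|$, and write \eqref{eq:sys} as
\begin{align*}
\rho_t&=-(\rho(u+Z))_x,\\
c_*\rho_x&=-(\rho u)_t-\big(\rho u(u+Z)+p-c_*\rho\big)_x+\rho(F+Gu).
\end{align*}
We use the inequality of Ne\v cas \cite{Nec}: if $\Omega$ is a unit square and $1<r<\infty$, then
\[
\Big\|h-\int_\Omega h\Big\|_{L^r(\Omega)}\le C_r\|\nabla h\|_{W^{-1,r}(\Omega)}\qquad\text{for all }h\in L^r(\Omega).
\]
Apply it with $h=\rho$ and $r=\gamma+1$ on each of the $k$ unit squares that make up $I\times\T$. The mean of $\rho$ on each square is $m$. Summing the $r$-th powers gives
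\[
\int_I\int_\T|\rho-m|^{\gamma+1}\le C\int_I\int_\T\rho^{\gamma+1}\big(|u|+|\sigma-\sigma_*|+k^{-3}\big)^{\gamma+1}.
\]
By Step 3 the right-hand side is $o(km^2)$. Since $\gamma>1$ and $m\to0$, we also have $km^{\gamma+1}=o(km^2)$. Therefore $\int_I\int_\T\rho^{\gamma+1}=o(km^2)$. This means that $\omega=0$, in contradiction with Step 3.
\end{proof}

\section{Decay in the $L^\infty$-norm}\label{sec:sup}

We first carry out the Lyapunov argument of \cite[Section 6]{BCH} for the Riemann invariant $w$ and a general weight. Only a one-sided bound is required on the time derivative of the weight. This matters because our weight contains the energy, whose dissipation is a measure.

\begin{lemma}\label{lem:lyap}
Let $(\rho,u)$ be a bounded entropy solution on $I\times\T$, with $I$ bounded. Let $\Psi$, $\Psi_x$ and $b$ belong to $L^\infty(I\times\T)$, with $\Psi_t\ge b$ in the sense of distributions. Assume that, a.e.\ on the set $\{w>e^\Psi\}$,
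\begin{equation}\label{eq:cond}
F+Gu-\theta\sigma Z_x\le w\big(b+(u+Z+\theta\sigma)\Psi_x\big).
\end{equation}
Then $V(t)=\max\{1,\esssup_x we^{-\Psi}\}$ is nonincreasing outside a null set of times.
\end{lemma}

\begin{proof}
For an integer $n\ge3$, let
\[
V_n(t)=\int_\T e^{-n\Psi}\rho\av{v_+^n}\,dx .
\]
Let $\Psi^\epsilon$ and $b^\epsilon$ be mollifications of $\Psi$ and $b$, so that $\Psi^\epsilon_t\ge b^\epsilon$. We test \eqref{eq:ent}, for $S=v_+^n$, with $e^{-n\Psi^\epsilon}$ times a nonnegative function of $t$. Since $\eta_S\ge0$, we may replace $\Psi^\epsilon_t$ by $b^\epsilon$. Letting $\epsilon\to0$ by dominated convergence, we get in the sense of distributions
\begin{equation}\label{eq:Vn}
V_n'\le n\int_\T e^{-n\Psi}\rho\av{v_+^{n-1}J(s)}\,dx,
\end{equation}
where
\[
J(s)=F+Gu-\theta\sigma sZ_x-v\big(b+(u+Z+\theta\sigma s)\Psi_x\big).
\]
In this proof, $C$ may depend on the solution and the weight, but not on $n$.

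On $\{w\le e^\Psi\}$ we have $e^{-n\Psi}v_+^{n-1}\le e^{-\Psi}$. This set therefore contributes at most $Cn$ to the right-hand side of \eqref{eq:Vn}.

On $\{w>e^\Psi\}$, condition \eqref{eq:cond} reads $J(1)\le0$. Hence $J(s)\le C\sigma(1-s)$. The functions $1+s$ and $v_+^{n-1}$ are nondecreasing in $s$. Chebyshev's integral inequality for the probability measure $(1-s)\pi(ds)$, followed by \eqref{eq:ibp}, gives
\[
\av{1-s^2}\;n\sigma\av{(1-s)v_+^{n-1}}\le n\sigma\av{(1-s^2)v_+^{n-1}}=2(\lambda+1)\av{s\,v_+^n}\le2(\lambda+1)\av{v_+^n}.
\]
This set therefore contributes at most $CV_n$.

We conclude that $V_n'\le CV_n+Cn$. So $V_n(t'')\le C(V_n(t')+n)$ for all $n$ and all $t'<t''$ outside a null set. Now $V_n(t)^{1/n}$ is the $L^n$ norm of $v_+e^{-\Psi}$ for the finite measure $\rho\,dx\,\pi(ds)$. It converges to $\esssup_xw_+e^{-\Psi}$, because $1$ is in the support of $\pi$ and $w=0$ in vacuum. The lemma follows by taking $n$-th roots and letting $n\to\infty$.
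\end{proof}

We now choose the weight. Define $\beta$ and $\nu>0$ by
\[
\beta=\min(\theta,1),\qquad e^{-6\nu}=1-\beta/2 .
\]

\begin{proposition}\label{prop:sup}
There is $\delta>0$, depending only on $\gamma$, with the following property. If an entropy solution on a bounded strip $(t_0,t_1)\times\T$ satisfies $B\le1$, $\Lambda\le\delta$ and $\overline E\le\delta m$, then $B\le e^{-\nu}$ a.e.\ on $(t_0+20/\beta,t_1)\times\T$.
\end{proposition}

\begin{proof}
Here $C$ depends only on $\gamma$. The quadratic form $(u,\sigma)\mapsto\av{(1-s)v^2}$ is positive definite. We can thus fix $A=A(\gamma)\ge1$ such that $A\av{(1-s)v^2}\ge1$ whenever $w\ge1/2$. Let $R(v)=Av^2-1$, so that $\eta_R=2AE-\rho$.

At a point where $w\ge e^{-6\nu}$ we have $w\ge1/2$ and $\sigma\le1$. At such a point, therefore,
\begin{gather}
(u+\theta\sigma)\eta_R-q_R=\theta\rho\sigma\av{(1-s)R(v)}\ge0,\label{eq:local}\\
u+\theta\sigma\ge w-(1-\beta)\sigma\ge\beta/2 .\label{eq:speed}
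\end{gather}

The function that replaces $x$ is
\begin{equation}\label{eq:Y}
Y=\frac1m\,\cI\eta_R .
\end{equation}
If $\delta\le1/(2A)$, then $|Y|\le2$. Since $R$ is convex, \eqref{eq:ent} and \eqref{eq:I} give
\[
mY_x=\eta_R-\overline{\eta_R},\qquad mY_t\ge mb_0:=-Q_R+\overline{Q_R}+\cI g_R .
\]
The energy flux is bounded by $CE$, because $B\le1$. Also $|\overline{\rho u}|\le\delta m$. The assumptions thus imply
\[
|\overline{\eta_R}+m|+|\overline{Q_R}|+|\cI g_R|\le C\delta m .
\]
Together with \eqref{eq:local} and \eqref{eq:speed}, this shows that on $\{w\ge e^{-6\nu}\}$
\begin{equation}\label{eq:mono}
b_0+(u+Z+\theta\sigma)Y_x\ge\frac{(u+\theta\sigma)\eta_R-q_R}{m}+(u+\theta\sigma)-C\delta\ge\frac\beta2-C\delta .
\end{equation}

Put $\tau=\beta(t-t_0)/4$ and restrict the solution to the times at which $\tau<6$. We take
\[
\Psi=\nu(Y+2-\tau),\qquad b=\nu(b_0-\beta/4).
\]
Then $-\nu\tau\le\Psi\le\nu(4-\tau)$. In particular $w>e^\Psi$ implies $w\ge e^{-6\nu}$. On the set $\{w>e^\Psi\}$, by \eqref{eq:mono}, the right-hand side of \eqref{eq:cond} is at least $\nu\beta/16$ if $\delta$ is small. The left-hand side is at most $C\delta$. So \eqref{eq:cond} holds for $\delta$ small enough.

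Since $w\le1$, we have $V(t)\le e^{\nu\tau}$, which tends to $1$ as $t\downarrow t_0$. Lemma~\ref{lem:lyap} then gives $w\le e^\Psi$ a.e. Hence $w\le e^{-\nu}$ for $5<\tau<6$. The same argument can be started at any time later than $t_0$, so $w\le e^{-\nu}$ for a.e.\ $t>t_0+20/\beta$. The bound on $-z$ follows by reflection.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
By restricting to compact subintervals, we may assume that $T<\infty$ and that the solution is bounded. Let $\delta$ be given by Proposition~\ref{prop:sup}, and set $\varepsilon_*=\min(\delta,\varepsilon_\delta)$ and $T_*=T_\delta+20/\beta$. Propositions~\ref{prop:energy} and~\ref{prop:sup} and the scaling \eqref{eq:scaling} show that, for every $K\ge\Lambda/\varepsilon_*$,
\begin{equation}\label{eq:step}
B\le K\ \text{ on }(t_0,T)\quad\Longrightarrow\quad B\le e^{-\nu}K\ \text{ on }(t_0+T_*/K,T).
\end{equation}
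Fix $K_0\ge\Lambda/\varepsilon_*$ and let $K_j=e^{j\nu}K_0$. For some $j$ we have $B\le K_j$ on $(0,T)$. Applying \eqref{eq:step} successively with $K_j,K_{j-1},\dots,K_1$, we obtain $B\le K_0$ for
\[
t>\sum_{i\ge1}\frac{T_*}{K_i}=\frac{T_*}{(e^\nu-1)K_0}.
\]
This time does not depend on $j$. Letting $K_0$ run over the rationals, we conclude that
\[
B\le\max\Big\{\frac{\Lambda}{\varepsilon_*},\frac{T_*}{(e^\nu-1)t}\Big\}\quad\text{a.e.},
\]
which proves \eqref{eq:bound}.
\end{proof}

\section{Time-periodic solutions via a fixed point}\label{sec:per}

This section proves Theorem~\ref{thm:per}. Its second assertion follows at once from Theorem~\ref{thm:bound} and \eqref{eq:change}, since $L$, $1/L$, $\dot L$ and $\ddot L$ are bounded.

For the first assertion we work with \eqref{eq:sys}, \eqref{eq:coef} and drop the tildes. The mass is $m=2M$, and the coefficients have the period $T'=\int_0^TL^{-1-\theta}dt$. We switch the forcing off at large amplitude, and then check that this has no effect. Let
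\[
K=2C_*\big(m^\theta+\|G\|_\infty+\|F\|_\infty^{1/2}\big).
\]
Choose $\chi$ supported in $(-K,K)$ and equal to $1$ on $[-K/2,K/2]$. Let $F^\kappa$ and $G^\kappa$ be smooth approximations of $F$ and $G$, with the same period, parity and bounds, which converge a.e.\ as $\kappa\to0$.

\medskip
\noindent\textbf{Step 1: periodic viscous solutions.}
Fix $\kappa$. Let $c$ be the constant of Lemma~\ref{lem:visc}(c) for the time $T'$ and the bound $|u|\le K$. Let $\mathcal C$ be the set of $(\rho,\rho u)\in C(\T)^2$ such that $\rho$ is even, $\rho u$ is odd, and
\[
\overline\rho=m,\qquad\rho\ge cm,\qquad|\rho u|\le K\rho-\rho^{1+\theta}.
\]
The last condition says that $B\le K$. The set $\mathcal C$ is closed, bounded and convex, and it contains $(m,0)$. By Lemma~\ref{lem:visc}, the time-$T'$ map of \eqref{eq:visc} with the coefficients $(0,F^\kappa,G^\kappa)$ is continuous and compact from $\mathcal C$ to itself. Schauder's theorem gives a fixed point. We thus have a symmetric $T'$-periodic classical solution of mass $m$ with $B\le K$.

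\medskip
\noindent\textbf{Step 2: removal of the viscosity and of the cut-off.}
By Proposition~\ref{prop:comp}, these solutions converge a.e.\ along a sequence $\kappa\to0$. Where the limiting density is positive, $w$ and $z$ converge as well. The limit is therefore a symmetric $T'$-periodic entropy solution of mass $m$ on $\R\times\T$, for the coefficients
\[
Z=0,\qquad\chi(w)\chi(z)F,\qquad\chi(w)\chi(z)G .
\]
These are bounded measurable functions of $(t,x)$, and the corresponding $\Lambda$ is at most $K/(2C_*)$. We apply Theorem~\ref{thm:bound} with an initial time tending to $-\infty$ and find $B\le K/2$ a.e. Hence $\chi(w)\chi(z)=1$ a.e., and the proof of Theorem~\ref{thm:per} is finished.\qed

\section{Statistically stationary solutions}\label{sec:stat}

This section proves Theorem~\ref{thm:stat}. We remove the noise by a shift of the velocity, and then apply the averaging procedure of Krylov and Bogoliubov to whole trajectories.

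\medskip
\noindent\textbf{Step 1: pathwise solutions.}
For a continuous path $W$, let $Z(t,x)=a(x)\cdot W(t)$. We say that $U=(\rho,\rho u)$ is a \emph{pathwise solution} if $(\rho,u-Z)$ is a symmetric entropy solution of \eqref{eq:sys} of mass $m$ with the coefficients
\begin{equation}\label{eq:coefW}
Z,\qquad F=-ZZ_x,\qquad G=-Z_x .
\end{equation}
For these coefficients \eqref{eq:phi} becomes
\begin{equation}\label{eq:path}
\iint\rho\Big\langle\big[\varphi_t+(u+\theta\sigma s)(\varphi_x-Z_x\varphi_\xi)\big](t,x,v-Z)\Big\rangle\,dx\,dt\ge0 .
\end{equation}
For $y\in\R^N$, replace $\varphi$ by $\varphi(t,x,\xi+a(x)\cdot y)$. This shows that a pathwise solution for $W$ is also a pathwise solution for $W-y$.

Consider a pathwise solution on $(0,\infty)$ and rational times $0<t_0<t_1$. Apply Theorem~\ref{thm:bound} on $(t_0,t_1)$ with the path $W-W(t_0)$. In this case
\[
\Lambda\le m^\theta+C\max_{[t_0,t_1]}|W-W(t_0)| .
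\]
Letting $t_0\to t-1$ and $t_1\downarrow t$, we obtain \eqref{eq:gauss} for a.e.\ $t>1$.

\medskip
\noindent\textbf{Step 2: a solution for positive times.}
Let $\mathcal X$ be the Polish space of pairs $(U,W)$, where $U\in L^1_{\rm loc}(\R\times\T)^2$ and $W\in C(\R;\R^N)$ with $W(0)=0$. The shifts
\[
\Theta_h(U,W)=(U(h+\cdot),W(h+\cdot)-W(h))
\]
form a continuous flow on $\mathcal X$. Call a law on $\mathcal X$ \emph{non-anticipating} if $W$ is a Brownian motion and (ii) holds. For each $t$, condition (ii) says that the joint law of two continuous functions on $\mathcal X$ is a product, one factor being the Wiener measure. Hence this class of laws is stable under shifts, mixtures and weak limits.

Solve \eqref{eq:visc} for $t\ge0$ with $\chi=1$, $\kappa=1/k$, the coefficients \eqref{eq:coefW} and the initial state $(m,0)$. Add $Z$ to the velocity, extend the result by $(m,0)$ for $t<0$, and call it $U^k[W]$. By uniqueness, the law of $(U^k[W],W)$ is non-anticipating.

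Let $\mathcal W$ be a compact set of paths. The set of all $(U^k[W],W)$ with $k\ge1$ and $W\in\mathcal W$ is relatively compact in $\mathcal X$. For bounded $k$ this follows from continuous dependence. For $k\to\infty$ it follows from Lemma~\ref{lem:visc}(a) and Proposition~\ref{prop:comp}, which also show that the limit points are pathwise solutions on $(0,\infty)$. Since the Wiener measure of $\mathcal W$ can be taken arbitrarily close to $1$, the laws are tight. Any limit $\PP_0$ is non-anticipating and, by the portmanteau theorem, is concentrated on pathwise solutions on $(0,\infty)$.

\medskip
\noindent\textbf{Step 3: averaging.}
For an integer $k\ge1$ define the non-anticipating law
\[
\PP_k=\frac1k\int_0^k(\Theta_h)_*\PP_0\,dh .
\]
Let $\mathcal S_j\subset\mathcal X$ be the set of pairs that are pathwise solutions on $(-j,j)$ and satisfy \eqref{eq:gauss} there. It is closed, by dominated convergence. Step 1 gives
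\[
\PP_k(\mathcal S_j)\ge1-(j+1)/k .
\]
If $(U,W)$ ranges over $\mathcal S_j$ with $W$ in a compact set, then $U|_{(-j,j)}$ ranges over a relatively compact subset of $L^1$, by \eqref{eq:gauss} and Proposition~\ref{prop:comp}. Thus the laws of $U|_{(-j,j)}$ under $\PP_k$ are tight for every $j$. It follows that the sequence $(\PP_k)$ is tight.

Let $\PP$ be a limit point. It is non-anticipating, and $\PP(\mathcal S_j)=1$ for all $j$. It is invariant under the shifts, because $(\Theta_h)_*\PP_k-\PP_k$ has total variation at most $2|h|/k$. This proves (i), (ii) and (iii). Finally, every non-anticipating pathwise solution satisfies (iv), as we check in Appendix~\ref{app:ito}.\qed

\section{Conclusion}

The entropy inequalities alone force an isentropic gas in a closed tube to forget the size of its initial state. As a result, no bounded forcing can produce an unbounded resonance, and periodic or statistically stationary regimes exist without smallness or damping. The weighted Lyapunov functions of boundary stabilization thus remain useful when the boundary is not dissipative, provided that the weight is allowed to depend on the solution.

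Several questions are left open. The constant $C_*$ comes from a compactness argument and is not explicit. We do not prove that the periodic or stationary solutions are unique or attracting. In particular, Theorem~\ref{thm:stat} gives a shift-invariant law on trajectories, and we do not construct a Markov semigroup. It would also be interesting to decide whether these solutions contain vacuum, and to recover Chester's profiles in the limit of weak forcing.

\appendix

\section{Proof of Lemma~\ref{lem:visc} and Proposition~\ref{prop:comp}}\label{app:visc}

We begin with Lemma~\ref{lem:visc}. System \eqref{eq:visc} is semilinear parabolic, and its nonlinearities are smooth on $\{\rho>0\}$. Duhamel's formula gives local existence, uniqueness, smoothing and continuous dependence, as long as $B$ and $1/\rho$ remain bounded. Mass is conserved, and symmetry follows from uniqueness. A direct computation gives
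\begin{multline*}
w_t+\Big(u+Z+\theta\sigma-2\kappa\frac{\rho_x}\rho\Big)w_x-\kappa w_{xx}\\
=\chi(w)\chi(z)(F+Gu)-\theta\sigma Z_x-\kappa\theta(\theta+1)\rho^{\theta-2}\rho_x^2,
\end{multline*}
and $-z$ satisfies the reflected equation. The maximum principle yields (b), as well as
\[
\frac{d}{dt}\max_xB\le\|F\|_\infty+\big(\|G\|_\infty+\theta\|Z_x\|_\infty\big)\max_xB,
\]
which gives (a).

The density solves a linear parabolic equation in divergence form with the bounded drift $u+Z$. By Aronson's estimate \cite{Aro}, its fundamental solution on $\R$ is at least $c_1t^{-1/2}e^{-c_2|x-y|^2/t}$ for $t\le T$. The constants $c_1,c_2>0$ depend only on $\kappa$, $T$ and the bound on the drift. Hence $\rho(t)\ge c\min\rho(0)$, so the solution exists on $[0,T]$. The same estimate gives (c). Assertion (d) follows from these bounds and parabolic smoothing.

We turn to Proposition~\ref{prop:comp}. Let $S\in C^2$. For entropy solutions, the argument of Step 1 in Section~\ref{sec:energy} shows that $\partial_t\eta_S+\partial_xQ_S$ is bounded in the space of measures. For viscous solutions,
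\begin{equation}\label{eq:viscent}
\partial_t\eta_S+\partial_xQ_S=g_S+\kappa\,\partial_x^2\eta_S-\kappa\nabla^2\eta_S(U_x,U_x).
\end{equation}
The choice $S=v^2/2$ gives
\begin{equation}\label{eq:diss}
\kappa\iint\big(\rho u_x^2+\theta^2\rho^{\gamma-2}\rho_x^2\big)\le C .
\end{equation}
Since $C_Sv^2/2\pm S$ is convex on the range of $v$, the last term of \eqref{eq:viscent} is then bounded in $L^1$ for every $S$. Next, multiply the mass equation by $\min(\rho,\epsilon)$ and use Young's inequality. This gives
\[
\kappa^2\iint_{\{\rho<\epsilon\}}\rho_x^2\le C(\kappa\epsilon+\epsilon^2).
\]
Combining this with \eqref{eq:diss} and with $|\partial_x\eta_S|\le C(|\rho_x|+\rho|u_x|)$, we see that $\kappa\partial_x\eta_S\to0$ in $L^2$.

In both cases $\partial_t\eta_S+\partial_xQ_S$ is also bounded in $W^{-1,\infty}$. By Murat's lemma \cite{Mur} it is relatively compact in $H^{-1}_{\rm loc}$. We apply the div-curl lemma to two such pairs. Since $Z_k$ converges uniformly, the terms containing $Z$ cancel on both sides. Thus, at a.e.\ point, the Young measure $\mathsf n$ of a subsequence satisfies
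\[
\int(\eta_1q_2-\eta_2q_1)\,d\mathsf n=\int\eta_1\,d\mathsf n\int q_2\,d\mathsf n-\int\eta_2\,d\mathsf n\int q_1\,d\mathsf n
\]
for all pairs of the form \eqref{eq:pairs}.

We now use the reduction theorem of DiPerna, Ding--Chen--Luo, Lions--Perthame--Tadmor and Lions--Perthame--Souganidis \cite{DiP,DCL,LPT,LPS}: for every $\gamma>1$, a probability measure with bounded support in $(\rho,u)$ which satisfies these relations is a Dirac mass in the variables $(\rho,\rho u)$. This gives the a.e.\ convergence of a subsequence. Each of $\eta_S$, $Q_S$ and $g_S$ is $\rho$ times a bounded quantity that converges a.e.\ on $\{\rho>0\}$. We can therefore pass to the limit in \eqref{eq:ent}, or in \eqref{eq:viscent} for convex $S$.\qed

\section{Proof of the entropy inequality in It\^o form}\label{app:ito}

Let $(U,W)$ be a non-anticipating pathwise solution. Fix $S$ and $\phi$ as in Theorem~\ref{thm:stat}(iv). For $y\in\R^N$ put
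\begin{gather*}
\Phi_y(t,x,\xi)=\phi(x)S\big(\xi+a(x)\cdot(y-W(t))\big),\\
H(t,y)=\int_\T\rho\av{\Phi_y(t,x,v)}\,dx,\qquad\Gamma(t,y)=\int_\T\rho\av{(u+\theta\sigma s)(\partial_x\Phi_y)(t,x,v)}\,dx .
\end{gather*}
Then $H(t,W(t))=\int\eta_S\phi\,dx$ and $\Gamma(t,W(t))=\int q_S\phi_x\,dx$. On bounded sets of $(t,y)$, the derivatives of $H$ and $\Gamma$ with respect to $y$ are bounded by finite random constants.

In \eqref{eq:path}, take for $\varphi$ the product of $\phi(x)S(\xi+a(x)\cdot y)$ and a cut-off in time. If $t'<t''$ are Lebesgue points of $t\mapsto U(t)\in L^1(\T)^2$, we get
\[
H(t'',y)\le H(t',y)+\int_{t'}^{t''}\Gamma(t,y)\,dt\qquad\text{for all }y .
\]
Choose $y=W(t'')$, write $\Delta=W(t'')-W(t')$, and expand $H(t',\cdot)$ at $W(t')$:
\begin{equation}\label{eq:taylor}
\Big[\int_\T\eta_S\phi\,dx\Big]_{t'}^{t''}\le\int_{t'}^{t''}\Gamma(t,W(t''))\,dt+A_1(t')\cdot\Delta+\tfrac12\,\Delta\cdot A_2(t')\Delta+O(|\Delta|^3).
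\end{equation}
Here
\[
A_1=\int_\T\rho\av{S'(v)}\phi\,a\,dx,\qquad A_2=\int_\T\rho\av{S''(v)}\phi\,a\otimes a\,dx .
\]
These processes are adapted, since at a Lebesgue point $U(t)$ is the limit of its averages over earlier times.

By Fubini's theorem, almost every deterministic time is almost surely a Lebesgue point. Let $t_1<t_2$ be two such times. We sum \eqref{eq:taylor} over the partition of $[t_1,t_2]$ induced by the grid $h+2^{-j}\mathbb Z$. By continuity of translations, for a.e.\ $h$ and along a subsequence of $j$, the left-endpoint step approximations of $A_1$ and $A_2$ converge in $\PP\otimes dt$ measure. They are bounded by a finite random constant, so they converge in $L^2(t_1,t_2)$ in probability. The four sums on the right-hand side therefore converge in probability, respectively, to
\[
\int_{t_1}^{t_2}\!\!\int_\T q_S\phi_x\,dx\,dt,\qquad\int_{t_1}^{t_2}A_1\cdot dW,\qquad\frac12\int_{t_1}^{t_2}\operatorname{tr}A_2\,dt,\qquad0 .
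\]
This is \eqref{eq:ito}.\qed

\end{document}
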